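\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{Thm}{Theorem}[section]
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Cor}[Thm]{Corollary}
\newtheorem{Def}[Thm]{Definition}
\theoremstyle{remark}
\newtheorem{Rem}[Thm]{Remark}

\newcommand{\ot}{\otimes}
\newcommand{\otL}{\otimes^{\mathbf L}}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Tor}{\operatorname{Tor}}
\newcommand{\gldim}{\operatorname{gldim}}
\newcommand{\cok}{\operatorname{coker}}
\newcommand{\ent}{\mathrm{in}}
\newcommand{\out}{\mathrm{out}}
\newcommand{\sh}{\mathrm{sh}}
\newcommand{\sP}{\mathsf P}
\newcommand{\sE}{\mathsf E}
\newcommand{\hN}{\widehat N}

\begin{document}

\title[Global dimension of Koszul algebras]{Finite global dimension is undecidable for Koszul algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Over any field, we attach to each Turing machine a connected Koszul algebra whose $n$-th component is nonzero exactly when the machine can run for $n$ steps from some configuration. It follows that no algorithm decides whether an algebra known to be Koszul is finite dimensional, noetherian, or of finite global dimension. In particular, the finite global dimension of a Koszul algebra is not bounded by any computable function of its number of generators. The proof constructs a finite dimensional algebra whose bimodules imitate a stack without producing higher Tor groups.
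\end{abstract}

\subjclass[2020]{16S37, 16E10, 16E05, 03D35}
\keywords{Algebraic Morse theory; Global dimension; Koszul algebra; Turing machine; Two-sided Anick resolution}

\maketitle
\tableofcontents

\section*{Introduction}

D.~Anick's resolution \cite{Anick} bounds the global dimension of an algebra in terms of a Gr\"obner-Shirshov basis, and algebraic Morse theory \cite{S06,JW,CLZ} gives a way to shrink it towards the minimal resolution. For a Koszul algebra the minimal resolution is known in advance: it is the Koszul complex. One therefore expects its length to be easy to control.

A.~Polishchuk and L.~Positselski proved that the Koszul algebras with $n$ generators have only finitely many Hilbert series \cite[Chapter 6]{PP}. So, for a fixed field $k$, the number
$$\gamma(n)=\max\{\gldim A \mid A \text{ Koszul},\ A_0=k,\ \dim A_1\leq n,\ \gldim A<\infty\}$$
is finite. They conjectured that $\gamma(n)=n$ \cite[Chapter 7, Section 1, Conjecture 2]{PP}. N.~Iyudu and S.~Shkarin \cite{IS} disproved this with the algebra $k\langle x,y,z\mid x^2+yx,xz,zy\rangle$, which has global dimension $4$. Its Anick resolution is infinite, and J.~Chen, Y.~Liu and G.~Zhou \cite[Section 7]{CLZ} reduced the two-sided version to the minimal one by a Morse matching. Tensor powers of this example give $\gamma(3n)\geq 4n$. We know of no superlinear lower bound in the literature.

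We prove that the conjecture has no effective replacement: \emph{$\gamma$ is not bounded above by any computable function, and finiteness of the global dimension is undecidable for Koszul algebras}; see Theorem~\ref{Thm: main} and Corollaries~\ref{Cor: undecidable} and~\ref{Cor: growth}.

The closest earlier undecidability theorem is also due to Anick \cite{Anick85}, who encoded Diophantine equations in Hilbert series of finitely presented graded algebras. There a solution shows up as a jump in a Hilbert series, accompanied by unexpected homology. Our algebras are Koszul whatever the outcome of the computation, so their homology has to be controlled in every degree.

Several ingredients come from elsewhere. Encoding a presentation by a quiver with three vertices is due to A.~Neeman, A.~Ranicki and A.~Schofield \cite{NRS}. OpenAI's counterexample to the finitistic dimension conjecture \cite{OAI} uses this encoding to run a process by iterating a tensor functor, and realises a direct summand together with an odd shift of itself. Such a shift would destroy Koszulness here, and most of our work goes into avoiding it. We also use forms of Higman's linearisation trick and of the Eilenberg swindle. The undecidable problem we start from is P.~Hooper's \cite{Hooper}.

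\medskip

The paper is organised in six sections.

The first one produces Koszul algebras from bimodules whose tensor powers have no higher Tor.

The second and third sections show how to express large complexes of free bimodules as tensor products over one small algebra.

The fourth section is the technical core. It turns these complexes into modules and removes all unwanted homology; see Theorem~\ref{Thm: factorisation}.

In the fifth section this is applied to two copies of the small algebra itself, which gives the operations of a stack. The last section simulates Turing machines with two stacks.

\medskip

Throughout, $k$ is a field and $\ot=\ot_k$. Modules over finite dimensional algebras are finite dimensional. Paths are composed like maps, so an arrow $\alpha:v\to w$ satisfies $\alpha=e_w\alpha e_v$. A $D$-bimodule is called free or projective if it is so over $D\ot D^{\rm op}$; by the Krull-Schmidt theorem, stably free bimodules are free. We write $T^n$ for a direct sum of $n$ copies of $T$, $T[j]$ for $T$ placed in homological degree $j$, and $\sE_j(T)$ for the complex $T\xrightarrow{1}T$ in degrees $j,j-1$. An automorphism written as a left or right subscript twists the action on that side.

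\section{Koszul algebras from tensor powers}

In this section, $\Lambda$ is a finite dimensional algebra and $M$ is a $\Lambda$-bimodule. Consider the connected graded algebra
$$A(M)=k\oplus M\oplus (M\ot_\Lambda M)\oplus (M\ot_\Lambda M\ot_\Lambda M)\oplus\cdots.$$
Recall that a connected graded algebra $A$ is Koszul if $\Tor_j^A(k,k)$ lies in internal degree $j$ for all $j$. The next result is in the spirit of Positselski's observation \cite{Pos} that Koszulness does not depend on the component of degree zero.

\begin{Thm}\label{Thm: Koszul}
If every derived tensor power $M\otL_\Lambda\cdots\otL_\Lambda M$ has homology only in degree $0$, then $A(M)$ is Koszul. In particular, it is presented by the generating space $M$ and the relation space $\ker(M\ot M\to M\ot_\Lambda M)$.
\end{Thm}

\begin{proof}
Let $J$ be the multiplication $\Lambda\ot\Lambda\to\Lambda$, viewed as a complex in degrees $1,0$. Up to sign, the part of internal degree $n\geq1$ of the reduced bar complex of $A(M)$ is
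\begin{equation}\label{Eq: bar}
M\ot_\Lambda J\ot_\Lambda M\ot_\Lambda\cdots\ot_\Lambda J\ot_\Lambda M,
\end{equation}
with $n$ factors $M$, shifted up by one. Indeed, choosing $\Lambda\ot\Lambda$ in a factor $J$ amounts to placing a bar there.

Let $F\to M$ be a resolution by free bimodules, and replace every $M$ in \eqref{Eq: bar} by $F$. For each choice of terms in the factors $J$ this is a quasi-isomorphism, by the hypothesis and the K\"unneth formula. So the total homology is unchanged. Since the terms of $F$ are free, we may next replace each $J$ by $H_1(J)[1]$. The resulting complex vanishes below degree $n-1$, whereas \eqref{Eq: bar} vanishes above degree $n-1$. Hence the bar homology of internal degree $n$ lies in homological degree $n$.
\end{proof}

\section{A universal algebra}

In this section we construct an algebra with a short presentation which has every algebra of exponentially larger size as a quotient, up to Morita equivalence.

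\begin{Def}
The \emph{length} of a presentation of a unital algebra by relations with integer coefficients is the number of generators plus the sum of $|c|(|u|+1)$ over all terms $cu$ of all relations, where $u$ is a word of length $|u|$. An algebra is \emph{$m$-small} if it has such a presentation of length at most $2^m-2$.
\end{Def}

\begin{Lem}\label{Lem: elementary}
An $m$-small algebra has a presentation with generators $\xi_i$, $i\in\{0,1\}^m$, and relations of the forms $\xi_i=1$, $\xi_i+\xi_j=\xi_l$ and $\xi_i\xi_j=\xi_l$.
\end{Lem}

\begin{proof}
Add a generator equal to $1$ and a generator $o$ with $o+o=o$. Write each relation as an equality of two sums of words. Add generators for the prefixes of these words and for the partial sums, and express the final equality $a=b$ as $a+o=b$. This uses at most $2^m$ generators. Set the unused ones equal to $1$.
\end{proof}

Let $R=R_m$ have generators $e^t_{ab}$ ($1\leq t\leq 3m$, $a,b\in\{0,1\}$), $\xi,\eta,\zeta,\omega$ and $p_1,\dots,p_5$. Divide the indices $t$ into three groups of size $m$, and impose the following relations:
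\begin{itemize}
\item[(R1)] for each $t$, the $e^t_{ab}$ are $2\times2$ matrix units with $e^t_{00}+e^t_{11}=1$, and those with different $t$ commute;
\item[(R2)] $\xi,\eta,\zeta,p_1,\dots,p_5$ commute with all $e^t_{00}$;
\item[(R3)] $\xi$, $\eta$, $\zeta$ commute with the $e^t_{ab}$ for $t$ outside the first, second, third group respectively;
\item[(R4)] $\omega=\xi\eta$ and $p_c^2=p_c$ for all $c$;
\item[(R5)] $p_1(\xi-\eta)=p_2(\xi-\zeta)=p_3(\xi-1)=p_4(\xi+\eta-\zeta)=p_5(\omega-\zeta)=0$.
\end{itemize}
This presentation has $O(m)$ generators and length $O(m^2)$, and its relations have degree at most two. Put $\nu=8^m$.

\begin{Prop}\label{Prop: universal}
For each $m$-small algebra $S$ there is a surjection $R\to M_\nu(S)$ whose kernel $\mathfrak a$ satisfies $\mathfrak a^2=\mathfrak a$.
\end{Prop}

\begin{proof}
The relations (R1) present $M_\nu(k)$, with rows indexed by triples $(i,j,l)$ of elements of $\{0,1\}^m$. Thus $R=M_\nu(R')$, where $R'$ is presented by the entries of the other generators and relations. By (R2) and (R3), $\xi,\eta,\zeta,p_c$ are diagonal, with entries $\xi_i,\eta_j,\zeta_l,p_{c,ijl}$ in position $(i,j,l)$. Apart from the definition of $\omega$, the remaining relations say that the $p_{c,ijl}$ are idempotents satisfying (R5) entrywise.

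Choose a presentation of $S$ as in Lemma~\ref{Lem: elementary}. Set $p_{1,ijl}=\delta_{ij}$ and $p_{2,ijl}=\delta_{il}$. For $c\geq3$, set $p_{c,ijl}$ equal to $1$ if the corresponding relation occurs in this presentation, and to $0$ otherwise. The resulting quotient of $R'$ is $S$, and the ideal factored out is generated by idempotents.
\end{proof}

Rename the generators of $R$ as $x_1,\dots,x_g$, put $x_0=1$, and write each relation as $r=\sum_{i,j\geq0}c^r_{ij}x_ix_j$. Let $K_1$ have basis $[x_1],\dots,[x_g]$, put $[x_0]=0$, and let $K_2$ have a basis of symbols $[r]$. The presentation gives the standard beginning of a free bimodule resolution of $R$,
$$K:\quad R\ot K_2\ot R\longrightarrow R\ot K_1\ot R\longrightarrow R\ot R,$$
where $[r]\mapsto\sum c^r_{ij}(x_i[x_j]+[x_i]x_j)$ and $[x_i]\mapsto x_i\ot1-1\ot x_i$.

\begin{Def}
A \emph{block} over a finite dimensional algebra $D$ is a complex
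$$K(Y,X)=Y\ot_RK\ot_RX,$$
where $Y$ is a $(D,R)$-bimodule and $X$ is an $(R,D)$-bimodule, both free of finite rank over $D$. Its three terms are free $D$-bimodules.
\end{Def}

\begin{Lem}\label{Lem: main block}
Let $S$ be finite dimensional and $m$-small, of projective dimension at most $2$ as a bimodule. Then some block over $S$ is isomorphic to $F\oplus Z[2]$, where $F$ is a projective bimodule resolution of $S$ and $Z$ is projective.
\end{Lem}

\begin{proof}
Put $\bar R=R/\mathfrak a=M_\nu(S)$. The homology of $\bar R\ot_RK\ot_R\bar R$ is $\bar R$ in degree $0$ and $\Tor_1^R(\bar R,\bar R)=\mathfrak a/\mathfrak a^2=0$ in degree $1$. Take for $Y$ and $X$ the first row and the first column of $\bar R$. Then $K(Y,X)$ has $H_0=S$ and $H_1=0$. The image of its differential $d_2$ is a second syzygy of $S$, hence projective. So $Z=\ker d_2$ splits off.
\end{proof}

\begin{Lem}\label{Lem: auxiliary block}
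Let $D$ be a bound quiver algebra with $r$ vertices, and suppose that $k^{r'}$ is $m$-small for some $r'>r$. For each $n\geq1$ there are a $(D,R)$-bimodule $Y$, a free right $D$-module $X$ and an integer $h\geq n$ with the following property. For every direct summand $Q$ of $(D\ot D)^n$, some action of $R$ on $X$ gives a block
$$K(Y,X)\cong Q[0]\oplus Q^*[2]\oplus\sE_1(T_1)\oplus\sE_2(T_2),\qquad Q\oplus Q^*\cong(D\ot D)^h.$$
Here $Q\oplus T_1$ and $Q^*\oplus T_2$ are free, being terms of the block.
\end{Lem}

\begin{proof}
The preceding proof, applied to $k^{r'}$, gives left $R$-modules $V_0,\dots,V_r$ and right $R$-modules $V_0',\dots,V_r'$ of dimension $\nu$ such that $K(V_i',V_j)$ has $\dim H_0=\delta_{ij}$ and $H_1=0$. Write $Q\cong\bigoplus_{i=1}^rDe_i\ot U_i$, where each $U_i$ is a summand of the right module $D^n$. Choose $U_0$ with $\bigoplus_{j=0}^rU_j\cong D^{rn}$, and put
$$Y=\bigoplus_{i=1}^rDe_i\ot V_i',\qquad X=\bigoplus_{j=0}^rV_j\ot U_j\cong D^{\nu rn}.$$
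Then $K(Y,X)=\bigoplus De_i\ot K(V_i',V_j)\ot U_j$. It has the stated form because complexes of vector spaces split. Comparing terms shows that $Q\oplus Q^*$ is stably free, hence free. Its rank $h$ is the alternating sum of the ranks of the terms, so it does not depend on $Q$. The case $Q=(D\ot D)^n$ gives $h\geq n$.
\end{proof}

\section{Linearisation via algebraic Morse theory}

In this section we express complexes assembled from blocks as tensor products over an algebra depending only on $m$.

We need algebraic Morse theory only for a matching with one arrow; see \cite[Theorem 3.3]{CLZ}. Suppose that a component $\varphi:U\to U'$ of the differential $d$ of a complex is invertible. Then the complex is the direct sum of a copy of $U\xrightarrow{1}U$ and a complex on the other summands, whose differential has components $d-d\varphi^{-1}d$. The latter is embedded by $z\mapsto z-\varphi^{-1}((dz)_{U'})$. The same change of basis works for $\Z/2$-graded complexes.

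Let $f_i:Y\to Y'$ and $g_i:X\to X'$, $1\leq i\leq n$, be module maps. Put $L=Y^n$ and $L'=(X')^n$, and define
\begin{align*}
\ent(y)&=(y,0,\dots,0),&\ent'(x)&=(g_1x,\dots,g_nx),\\
\sh(y_1,\dots,y_n)&=(0,y_1,\dots,y_{n-1}),&\sh'(z_1,\dots,z_n)&=(z_2,\dots,z_n,0),\\
\out(y_1,\dots,y_n)&=\textstyle\sum_if_iy_i,&\out'(z_1,\dots,z_n)&=z_1.
\end{align*}
The \emph{bridge} of $\sum f_i\ot g_i$ is the diagram
$$Y\ot X\xrightarrow{\ \ent\ot\ent'\ }L\ot L'\xleftarrow{\ 1-\sh\ot\sh'\ }L\ot L'\xrightarrow{\ -\out\ot\out'\ }Y'\ot X'.$$
Its middle arrow is invertible. Matching it leaves the zigzag of weight
\begin{equation}\label{Eq: bridge}
\sum_{j\geq0}(\out\circ\sh^j\circ\ent)\ot(\out'\circ(\sh')^j\circ\ent')=\sum_if_i\ot g_i.
\end{equation}
This also holds for tensor products over an algebra for which all $f_i$ and $g_i$ are linear. Thus a sum of arbitrarily many tensors can be traded for four tensors.

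\begin{Def}
A bound quiver algebra is \emph{overlap-free} if its quiver has no oriented cycle, its relations are quadratic, and no arrow occurs in the relations both as a first arrow and as a last arrow.
\end{Def}

\begin{Lem}\label{Lem: overlap}
An overlap-free algebra has projective dimension at most $2$ as a bimodule.
\end{Lem}

\begin{proof}
After row reduction, the relations have distinct tips which do not overlap. So they form a Gr\"obner-Shirshov basis, and there are no Anick $2$-chains. The two-sided Anick resolution \cite[Section 4]{CLZ}, whose $n$-th term is generated by the $(n-1)$-chains, has length at most $2$.
\end{proof}

Define an overlap-free algebra $C=C_m$ as follows. Start with vertices $s_0,s_1$, $t_0,t_1$ and $u_0,\dots,u_3$. For each $c\in\{0,1\}$ draw arrows $a_0,\dots,a_g:s_c\to t_c$ and $b_0,\dots,b_g:t_c\to u_c$, subject to
\begin{equation}\label{Eq: relations}
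b_ja_0=b_0a_j,\qquad\sum_{i,j}c^r_{ij}b_ia_j=0
\end{equation}
for all $j$ and $r$. For each pair $(s_c,u_j)$ add two vertices $l,l'$, an arrow $s_c\to l'$, two arrows $l\to l'$ and an arrow $l\to u_j$.

\begin{Def}
An \emph{assembly} over $D$ is a $\Z$-graded or $\Z/2$-graded complex $\Phi$ of the following form. Take the direct sum of shifts of two blocks $K(Y_c,X_c)$, $c=0,1$, and of two bimodules $Y_j\ot X_j$, $j=2,3$, with $Y_j$ and $X_j$ free. Then add to the differential arbitrary bimodule maps of degree $-1$
$$h_{cj}:Y_c\ot K_2\ot X_c\longrightarrow Y_j\ot X_j\qquad(c=0,1,\ \ 0\leq j\leq3).$$
The four targets are called the \emph{bottom terms}.
\end{Def}

Nothing enters the domain of $h_{cj}$ and nothing leaves its target, so $\Phi$ is indeed a complex.

\begin{Prop}\label{Prop: linearisation}
For each assembly $\Phi$ there are a complex of $(D,C)$-bimodules $\sP=\bigoplus_vY_v\ot e_vC$ and a $(C,D)$-bimodule $I$ such that:
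\begin{itemize}
\item[(a)] all $Y_v$ and all $e_vI$ are free over $D$;
\item[(b)] $\sP\ot_CI$ is the direct sum of a copy of $\Phi$ and complexes $\sE_i(T)$ with $T$ free, and the bottom terms of this copy are the terms $Y_{u_j}\ot e_{u_j}I$;
\item[(c)] $\sP$ and the ranks of the $e_vI$ depend neither on the maps $h_{cj}$ nor on the actions of $R$ on $X_0$ and $X_1$.
\end{itemize}
\end{Prop}

\begin{proof}
Put $Y_{s_c}=Y_c\ot K_2$, $Y_{t_c}=Y_c\ot K_1$ and $Y_{u_j}=Y_j$, in the degrees prescribed by $\Phi$. Let $I$ be $X_c$ at $s_c$ and $t_c$, and $X_j$ at $u_j$, with $a_i$ and $b_i$ acting as $x_i$. Define
\begin{align*}
d(y\ot[r]\ot e_{s_c})&=\textstyle\sum c^r_{ij}\,(yx_i\ot[x_j]\ot a_0+y\ot[x_i]\ot a_j),\\
d(y\ot[x_i]\ot e_{t_c})&=yx_i\ot b_0-y\ot b_i.
\end{align*}
The composite of these maps has value
$$\textstyle\sum c^r_{ij}\,\big(yx_ix_j\ot b_0a_0+yx_i\ot(b_0a_j-b_ja_0)-y\ot b_ia_j\big),$$
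which is zero by \eqref{Eq: relations} and the relations of $R$. Tensoring with $I$ recovers the blocks.

For each pair $(c,j)$ allowed by the degrees, fix a basis $(f_i)$ of $\operatorname{Hom}_D(Y_{s_c},Y_j)$ and write $h_{cj}=\sum f_i\ot g_i$. At the corresponding vertices $l,l'$, use $L$ for $\sP$ and $L'$ for $I$. The left factors of the four tensors in the bridge give further components of $d$, along the four arrows. Their right factors give the action of these arrows on $I$. For the other pairs use zero spaces. These arrows run from sources to sinks of the quiver, so still $d^2=0$.

Now (a) and (c) are clear, and (b) follows from \eqref{Eq: bridge} by matching the middle arrow of each bridge.
\end{proof}

\section{Factorisations of bimodules}

In this section we replace complexes by modules.

Let $N$ be the algebra of the quiver $0\rightleftarrows1$ with all paths of length two equal to zero. Write $\pi_0,\pi_1$ for its vertex idempotents, $\varepsilon$ for the sum of its arrows, and $k_0,k_1$ for its simple left modules, with indices modulo $2$. An $N$-module is a $\Z/2$-graded complex with differential $\varepsilon$. Let $\rho$ be the involution of $N$ which exchanges $\pi_0,\pi_1$ and fixes $\varepsilon$. Put
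$$N^{(j)}={}_{\rho^j}N,\qquad\hN=N\oplus N_\rho,\qquad\hN^{(j)}=N^{(j)}\ot_N\hN.$$

Fix an overlap-free algebra $S$ with $r$ vertices such that $S$ and $k^{2r+1}$ are $m$-small. Fix also an automorphism $\beta$ of $S$ with $\beta^2=1$ which fixes the vertex idempotents. Twisting by $\beta$ on either side preserves the isomorphism class of any projective module or bimodule. Set
$$D=S\ot N,\qquad\tau=\beta\ot\rho,\qquad W_D=D\oplus D_\tau.$$

\begin{Def}
An $(N,D)$-bimodule is \emph{balanced} if it has a right $D$-linear involution $\theta$ with $\theta(nx)=\rho(n)\theta(x)$.

For a bound quiver algebra $B$, a \emph{$B$-factorisation} of a $D$-bimodule $M$ consists of a $(D,B\ot N)$-bimodule $P$ and a $(B\ot N,D)$-bimodule $I$ such that:
\begin{itemize}
\item[(F1)] $P$ and $I$ are projective over $D$;
\item[(F2)] $e_vI$ is balanced for every vertex $v$;
\item[(F3)] $P\ot_{B\ot N}I\cong M$, and $\Tor_i^{B\ot N}(P,I)=0$ for $i>0$.
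\end{itemize}
A sub-bimodule of $M$ has \emph{parity $j$} if it lies in the image of $P\pi_j\ot\pi_jI$. For a $(D,N)$-bimodule $Y$ and an $(N,D)$-bimodule $X$, a map $Y\ot_NX\to M$ is \emph{elementary} if it equals $\sum f_i\ot g_i$ for bimodule maps $f_i:Y\to P$ and $g_i:X\to I$.
\end{Def}

The involutions in (F2) need not commute with the arrows of $B$. Since $N_\rho\cong{}_\rho N$, the bimodule $X\ot\hN$ is balanced for every right $S$-module $X$. Factorisations over $B$ and $B'$ have a direct sum, which is a factorisation over $B\times B'$.

Our goal is to factorise $W_D^2$. We first obtain it together with an unwanted summand. We then enlarge that summand twice, until it has a form which can be removed.

\subsection*{The diagonal, up to a summand}

Let $\bar C=C/(e_{u_0},e_{u_1})$. Its quiver has no path of length two. Let $C^\circ$ be the one-point extension of $C$ with a new sink $\circ$ such that the radical of $e_\circ C^\circ$ is the right module $\bar C^\vee=\operatorname{Hom}_k(\bar C,k)$.

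Explicitly, there is an arrow $\alpha^\vee:v\to\circ$ for each arrow $\alpha:s\to v$ of $\bar C$, and an arrow $e_v^\vee:v\to\circ$ for each sink $v$ of $\bar C$. The new paths of length two are zero, except for the paths $\alpha^\vee\alpha$, and two of these are equal when they have the same source. So $C^\circ$ is overlap-free.

\begin{Lem}\label{Lem: step 1}
There are an $(S,C^\circ)$-bimodule $P'$ and a $(C^\circ,S)$-bimodule $I'$, both projective over $S$, with $P'\otL_{C^\circ}I'\cong(S\oplus Z)[0]$ for a projective $S$-bimodule $Z$.
\end{Lem}

\begin{proof}
Take the block $F\oplus Z[2]$ given by Lemmas~\ref{Lem: main block} and~\ref{Lem: overlap}, and the block of Lemma~\ref{Lem: auxiliary block} for $Q=Z$, both unshifted. Add the free bimodule $Z\oplus Z^*\cong S\ot S^h$ in degree $1$, and map the summands $Z[2]$ and $Z^*[2]$ identically to it. This assembly has homology $(S\oplus Z)[0]$. Proposition~\ref{Prop: linearisation} gives a complex $\sP_2\to\sP_1\to\sP_0$ and a bimodule $I'$, which we extend by zero at $\circ$.

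The term $\sP_2$ is the sum of the $Y_v\ot e_v$ over the sources $v$. At each such $v$ with $Y_v\neq0$, one component of the differential is the map $\ent$ or the identity of a bridge. Hence $\sP_2\to\sP_1$ is a split injection of left $S$-modules. Its cokernel $T$ is an $(S,\bar C)$-bimodule, projective over $S$. The bimodule map
$$T\longrightarrow\operatorname{Hom}_k(\bar C,T)=T\ot\bar C^\vee\subseteq T\ot e_\circ C^\circ,\qquad t\longmapsto(c\mapsto tc),$$
is split over $S$ by evaluation at $1$. Adding it to the differential gives a complex
$$0\to\sP_2\to\sP_1\to\sP_0\oplus(T\ot e_\circ C^\circ)$$
of projective right $C^\circ$-modules. It is exact and split over $S$, so it resolves a bimodule $P'$ which is projective over $S$. The added term vanishes on tensoring with $I'$.
\end{proof}

\subsection*{Completing the unwanted summand}

\begin{Lem}\label{Lem: step 2}
For each projective $S$-bimodule $Z'$ there is a $C$-factorisation of
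$$\bigoplus_{j=0,1}\big((Z'\ot\hN^{(j)})\oplus Q^{(j)}\big),$$
where $Q^{(j)}$ is a projective $D$-bimodule of parity $j$. Moreover, for each bimodule map $\varphi:S\ot S^h\to Z'$, the map
$$\varphi\ot1:(S\ot N^{(j)})\ot_N(S^h\ot\hN)\longrightarrow Z'\ot\hN^{(j)}$$
is elementary.
\end{Lem}

\begin{proof}
Take the block of Lemma~\ref{Lem: auxiliary block} over $S$ for $Q=Z'$. Add the free bimodule $Q\oplus Q^*$ in degree $1$, and map $Q^*[2]$ identically to it. For this assembly, Proposition~\ref{Prop: linearisation} gives $\sP$ and $I$ with
$$\sP\ot_CI=Z'[0]\oplus Z'[1]\oplus\Theta.$$
Both copies of $Z'$ lie in bottom terms, and $\Theta$ is a sum of complexes $\sE_i(T)$ with $T$ projective.

For a complex $\Psi$ and a left $N$-module $V$, give $\Psi\ot V$ the left $N$-action of the total $\Z/2$-graded complex:
$$\varepsilon(\psi\ot v)=d\psi\ot v+(-1)^{|\psi|}\psi\ot\varepsilon v.$$
Then $P=\sP\ot N$ is a $(D,C\ot N)$-bimodule which is projective on the right. It is also projective on the left, since the subquotients of its filtration by the degree in $\sP$ are so. Thus $(P,I\ot\hN)$ is a factorisation of $(\sP\ot_CI)\ot\hN$.

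If $u$ is the vertex of a bottom term of degree $j$, then $Y_u\ot e_u\ot N$ is a $(D,N)$-sub-bimodule of $P$. It is isomorphic to $Y_u\ot N^{(j)}$; for $j=1$ the sign is removed by left multiplication by $\pi_0-\pi_1$. So $Z'[j]$ contributes $Z'\ot\hN^{(j)}$. Every bimodule map $S\ot S^h\to Y_u\ot e_uI$ is a sum of tensors of module maps, whence $\varphi\ot1$ is elementary.

Finally, consider $\sE_i(T)\ot\hN$. The elements $t\ot v$, with $t$ in degree $i$ and $v\in\pi_j\hN$, induce a map
$$\bigoplus_{j=0,1}T\ot(N\pi_{i+j}\ot\pi_j\hN)\longrightarrow\sE_i(T)\ot\hN.$$
It is bijective, because $\varepsilon(t\ot v)=dt\ot v\pm t\ot\varepsilon v$. The $j$-th summand is a projective $D$-bimodule. It has parity $j$, since its generators do.
\end{proof}

The next lemma is the swindle. It is here that the infinite global dimension of $N$ is essential.

\begin{Lem}\label{Lem: step 3}
For any projective $D$-bimodules $Q^{(0)},Q^{(1)}$ there is a $C$-factorisation of a bimodule $G^{(0)}\oplus G^{(1)}$ such that $G^{(j)}$ has parity $j$ and $G^{(j)}\oplus Q^{(j)}$ is free.
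\end{Lem}

\begin{proof}
Choose $n$ such that both $Q^{(j)}$ are summands of $(D\ot D)^n$, and apply Lemma~\ref{Lem: auxiliary block} over $D$. To a decomposition $(D\ot D)^n=Q_0\oplus Q_1$ we attach a $\Z/2$-graded assembly. For $c=0,1$ take the block of $Q_c$, shifted by $c$, and a copy of $(D\ot D)^{h-n}$ in degree $c$. By the Krull-Schmidt theorem,
$$Q_c^*\cong Q_{1-c}\oplus(D\ot D)^{h-n}.$$
Use these isomorphisms, extended by zero on the summands $T_2$, as the additional maps.

Let $\sP$ and $I$ be given by Proposition~\ref{Prop: linearisation}. Then $\Psi=\sP\ot_CI$ is a sum of complexes $\sE_j(T)$. For fixed $j\in\Z/2$, the bimodules $T$ which occur are the summands $Q_j^*$ and $T_2$ of block $j$, the summand $T_1$ of block $1-j$, and some free bimodules. Their sum is $\cok(\Psi_{j+1}\to\Psi_j)$. Hence $\Psi$ is exact, and the last sentence of Lemma~\ref{Lem: auxiliary block} shows that
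\begin{equation}\label{Eq: cokernel}
\cok(\Psi_{j+1}\to\Psi_j)\oplus Q_{1-j}\ \text{ is free}.
\end{equation}

Regard $\sP$ as a $(D,C\ot N)$-bimodule $P$, with $P\pi_j=\sP_j$ and $\varepsilon$ acting on the right as $d$. It is projective over $C$, and $k_j$ has the resolution $\cdots\to N\pi_{j+1}\to N\pi_j$. Therefore
$$P\otL_{C\ot N}(I\ot k_j)\cong(\cdots\to\Psi_j\to\Psi_{j+1}\to\Psi_j),$$
whose only homology is the cokernel in \eqref{Eq: cokernel}, in degree $0$.

For each $j$, let $I^{(j)}$ come from a decomposition with $Q_{1-j}\cong Q^{(j)}$. By Proposition~\ref{Prop: linearisation}(c), the two decompositions give the same $P$, and $e_vI^{(0)}\cong e_vI^{(1)}$ for all $v$. So $(I^{(0)}\ot k_0)\oplus(I^{(1)}\ot k_1)$ satisfies (F2), and together with $P$ it is the required factorisation.
\end{proof}

\subsection*{Removing a summand}

For a bound quiver algebra $B$, form $B^+$ by adding four vertices $a',a,l,l'$, arrows
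$$\lambda:a'\to a,\qquad\mu:a\to l',\qquad\sigma_0,\sigma_1:l\to l',\qquad o_v:l\to v$$
for all old vertices $v$, and the relation $\mu\lambda=0$. If $B$ is overlap-free, then so is $B^+$.

\begin{Lem}\label{Lem: removal}
Let $(P,I)$ be a $B$-factorisation of $M$. Let $Y$ be a $(D,N)$-bimodule which is projective on each side, and let $\iota:X'\to X$ be a map of balanced bimodules which are projective over $D$. Suppose that $\psi=\sum f_i\ot g_i$ is elementary, that $g_i\iota=0$ for all $i$, and that
\begin{equation}\label{Eq: removal}
0\longrightarrow Y\ot_NX'\xrightarrow{1\ot\iota}Y\ot_NX\xrightarrow{\ \psi\ }M
\end{equation}
is exact. Then $\cok\psi$ has a $B^+$-factorisation $(P^+,I^+)$, and the projection $M\to\cok\psi$ is induced by bimodule maps $P\to P^+$ and $I\to I^+$.
\end{Lem}

\begin{proof}
Form the bridge of $\psi$, so that $L=Y^n$ and $L'=I^n$. Extend $I$ to $I^+$ by placing $X',X,L',L'$ at $a',a,l,l'$, with $\lambda,\mu,\sigma_0,\sigma_1,o_v$ acting as $\iota,\ent',1,\sh',e_v\out'$. The new relation holds, and $I^+$ satisfies (F1) and (F2).

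Let $e$ be the sum of the old vertex idempotents. Consider the complex
$$Y\ot e_{a'}B^+\longrightarrow(Y\ot e_aB^+)\oplus(L\ot e_lB^+)\longrightarrow(L\ot e_{l'}B^+)\oplus(P\ot_BeB^+)$$
given by $y\ot e_{a'}\mapsto y\ot\lambda$, by $y\ot e_a\mapsto\ent(y)\ot\mu$, and by
$$z\ot e_l\longmapsto z\ot\sigma_0-\sh(z)\ot\sigma_1-\out(z)\ot\textstyle\sum_vo_v.$$
Multiply it on the right by the vertex idempotents. At $a'$, the first map is bijective and the last term is zero. At $a$ and $l$, the first term is zero and the second map is split injective over $D$. At the other vertices only the last term survives. So this complex resolves a bimodule $P^+$ which is projective over $D$.

All its summands except $P\ot_BeB^+$ are projective over $B^+\ot N$. Since $eB^+$ is free as a left $B$-module and projective as a right $B^+$-module,
$$(P\ot_BeB^+)\otL_{B^+\ot N}I^+\cong P\otL_{B\ot N}I\cong M.$$
Thus $P^+\otL_{B^+\ot N}I^+$ is computed by tensoring the resolution with $I^+$. The result is \eqref{Eq: removal} with $\psi$ replaced by its bridge, and \eqref{Eq: bridge} completes the proof.
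\end{proof}

Put $B_m=(C^\circ\times C\times C)^{++++}$. This algebra is overlap-free and depends only on $m$. It has a bounded number of vertices, $O(m)$ arrows, and relations with integer coefficients of total length $O(m^2)$.

\begin{Thm}\label{Thm: factorisation}
The bimodule $W_D^2$ has a $B_m$-factorisation.
\end{Thm}

\begin{proof}
With $P',I',Z$ as in Lemma~\ref{Lem: step 1}, the pair
$$\bigoplus_{j=0,1}{}_{\tau^j}(P'\ot N),\qquad\bigoplus_{i=0,1}(I'\ot N)_{\tau^i}$$
is a $C^\circ$-factorisation of $W_D^2\oplus\bigoplus_j(Z\ot\hN^{(j)})$. Condition (F2) holds because $(e_vI')_\beta\cong e_vI'$.

Choose $Z'$ with $Z\oplus Z'\cong H=S\ot S^h$. Add the factorisation of Lemma~\ref{Lem: step 2} for $Z'$, and then that of Lemma~\ref{Lem: step 3} for the resulting $Q^{(j)}$. We obtain a factorisation $(P,I)$, over $C^\circ\times C\times C$, of
$$W_D^2\oplus\bigoplus_{j=0,1}(H\ot\hN^{(j)})\oplus\bigoplus_{j=0,1}F^{(j)},$$
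where $F^{(j)}$ is a free $D$-bimodule of parity $j$. We remove the four extra summands one at a time by Lemma~\ref{Lem: removal}. By its last assertion, it is enough to check the hypotheses for $(P,I)$.

For $H\ot\hN^{(j)}$, take $Y=S\ot N^{(j)}$, $X=S^h\ot\hN$ and $X'=0$, and let $\psi$ be the inclusion. Its $Z'$-component is elementary by Lemma~\ref{Lem: step 2}. Its $Z$-component comes from two maps $H\to{}_{\beta^j}P'\ot_{C^\circ}I'_{\beta^i}$, $i=0,1$. As $H$ is free, these lift to the tensor products over $k$, where they are sums of tensors of module maps. So this component is elementary too.

For $F^{(j)}\cong D\ot D^q$, take
$$Y=D\ot\pi_jN,\qquad X=N\ot D^q,\qquad X'=(k_0\oplus k_1)\ot D^q,$$
where $N$ acts on the factors $\pi_jN$, $N$ and $k_0\oplus k_1$. Let $\iota$ map $k_j$ onto the socle of $N\pi_{j+1}$ and kill $k_{j+1}$. Then
$$Y\ot_NX=D\ot(k\pi_j\oplus k\pi_j\varepsilon)\ot D^q,$$
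and $1\ot\iota$ is an isomorphism onto the second summand.

Write the $s$-th free generator of $F^{(j)}$ as a sum of elements $p\ot x$ with $p\in P\pi_j$ and $x\in\pi_jI$. For each of them define $f:Y\to P$ by $1\ot\pi_j\mapsto p$. Define $g:X\to I$ by sending $\pi_j$ tensored with the $s$-th basis vector to $x$, and by letting it vanish on the other basis vectors and on $N\pi_{j+1}\ot D^q$. Then $g\iota=0$, and the sum of all these $f\ot g$ maps the first summand isomorphically onto $F^{(j)}$. So \eqref{Eq: removal} is exact.
\end{proof}

\section{A stack of bimodules}

In this section we exploit the fact that $B_m$ has size $O(m^2)$, whereas $S$ may have size almost $2^m$.

\begin{Thm}\label{Thm: stack}
There are a finite dimensional algebra $\Gamma$, an automorphism $\tau$ with $\tau^2=1$, and $\Gamma$-bimodules $P_0,P_1,I_0,I_1$ such that, for $W=\Gamma\oplus\Gamma_\tau$:
\begin{itemize}
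\item[(a)] each $P_a$ is projective on the left, and each $I_b$ is projective on the right;
\item[(b)] $W\ot_\Gamma I_b\cong I_b^2$;
\item[(c)] $P_a\otL_\Gamma I_b$ is isomorphic to $W^2$ if $a=b$, and is zero otherwise.
\end{itemize}
\end{Thm}

\begin{proof}
Let $B$ have the vertices of $B_m$, two copies $\alpha,\alpha'$ of each of its arrows, and the relations of $B_m$ on each of the two sets of arrows. Let $\beta$ exchange $\alpha$ and $\alpha'$. Then $B$ is overlap-free. Each of its normal words is uniquely the product of a normal word of $B_m$ and a normal word that is trivial or has a primed leftmost arrow. Hence $B$ is a projective left $B_m$-module.

The algebra $S=B\times B$ has a bounded number $r$ of vertices and a presentation of length $O(m^2)$. Fix $m$ so large that $S$ and $k^{2r+1}$ are $m$-small. Put $\Gamma=B\ot N$ and $\tau=\beta\ot\rho$. Theorem~\ref{Thm: factorisation} applies to $S$ and $\beta\times\beta$, with $D=\Gamma\times\Gamma$, and gives a $B_m$-factorisation $(P,I)$ of $W_D^2$.

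Let $\theta$ be the sum of the involutions of the $e_vI$. Extend the action on $I$ from $B_m\ot N$ to $\Gamma$ by letting $\alpha'$ act as $\theta\alpha\theta$. These operators commute with $N$ and $D$ and satisfy the primed relations. Moreover $\theta$ is an isomorphism $I\cong{}_\tau I$, which gives (b).

Put $\widetilde P=P\ot_{B_m}B$. As $B$ is projective over $B_m$, the module $\widetilde P$ is projective over $D$, and
$$\widetilde P\otL_\Gamma I\cong P\otL_{B_m\ot N}I\cong W_D^2.$$
Take for $P_a$ and $I_b$ the components of $\widetilde P$ and $I$ belonging to the two factors of $D$.
\end{proof}

On the set of infinite binary sequences, consider the maps $i_a:x\mapsto ax$ and the partial maps $p_a:ax\mapsto x$, for $a\in\{0,1\}$. A word $u$ in these four letters defines a partial map by composition. Let $F_u$ be the derived tensor product over $\Gamma$ of the corresponding bimodules $I_a$ and $P_a$, in the same order.

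\begin{Cor}\label{Cor: words}
Each $F_u$ has homology only in degree $0$. It is nonzero if and only if the partial map of $u$ has nonempty domain.
\end{Cor}

\begin{proof}
Allow a fifth letter $w$, standing for the identity map and for the bimodule $W$. The substitutions $p_ai_a\to w$ and $wi_b\to i_b$ shorten a word and preserve its partial map. By Theorem~\ref{Thm: stack}, the old complex is the sum of two copies of the new one. If a subword $p_ai_b$ with $a\neq b$ appears, then the domain is empty and the complex is zero.

Otherwise we reach a word $u=u'u''$, where $u'$ involves only the $i_a$, and $u''$ only the $p_a$ and $w$. Its domain is nonempty. The factors of $F_{u'}$ are projective on the right and those of $F_{u''}$ on the left, so $F_u$ has homology only in degree $0$. Finally, multiplying $u$ by suitable letters $p_a$ on the left and $i_a$ on the right gives a word which reduces to a power of $w$. The complex of that word is nonzero, hence so is $F_u$.
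\end{proof}

\section{Koszul algebras attached to Turing machines}

In this section we prove the results announced in the introduction.

A \emph{configuration} of a deterministic one-tape Turing machine consists of a state, a head position and a two-sided infinite tape with arbitrary contents. The machine is \emph{mortal} if it halts from every configuration. The first $n$ steps depend only on the state and on finitely many cells around the head. So, by compactness, a machine is mortal if and only if the lengths of its runs are bounded.

\begin{Thm}[Hooper \cite{Hooper}]\label{Thm: Hooper}
No algorithm decides whether a given Turing machine is mortal.
\end{Thm}

\begin{Thm}\label{Thm: main}
Let $k$ be any field. There is an algorithm which, given a Turing machine, produces a finite quadratic presentation, with coefficients in the prime field, of a connected graded $k$-algebra $A$ such that:
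\begin{itemize}
\item[(a)] $A$ is Koszul;
\item[(b)] if the machine can run for $n$ steps from some configuration, then $\dim A_n\geq2^n$, and otherwise $A_n=0$.
\end{itemize}
The quadratic dual $A^!$ is a Koszul algebra whose global dimension is the supremum of the lengths of the runs of the machine.
\end{Thm}

\begin{proof}
All assertions are preserved by field extension, so let $k$ be a prime field. Fix the finite data of Theorem~\ref{Thm: stack} once and for all.

We may assume that the tape alphabet is $\{0,1\}^s$ for some $s\geq1$, since adding symbols on which the machine halts does not change the possible lengths of runs. Record a configuration as $(q,x,y)$. Here $q$ lies in the set $\mathcal Q$ of states, and the binary sequences $x$ and $y$ list the cells on the two sides of the head, read outwards, with $y$ starting at the scanned cell. An instruction which reads $a$ in state $q$, writes $b$ and enters state $q'$ acts by
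$$(q,x,ay)\mapsto(q',bx,y)\qquad\text{or}\qquad(q,cx,ay)\mapsto(q',x,cby),$$
according as the head moves right or left; in the second case $c$ ranges over the alphabet. So the transition map is the union of finitely many partial maps
$$t:(q_t,x,y)\longmapsto(q_t',u_t(x),v_t(y)),$$
where $u_t$ and $v_t$ are words in $i_0,i_1,p_0,p_1$.

Let $k_{q'q}$ be the one-dimensional $k^{\mathcal Q}$-bimodule supported at $q'$ on the left and at $q$ on the right. By Corollary~\ref{Cor: words}, each $F_u$ is an ordinary bimodule. Put
$$\Lambda=k^{\mathcal Q}\ot\Gamma\ot\Gamma,\qquad M=\bigoplus_t\,(k_{q_t'q_t}\ot F_{u_t}\ot F_{v_t})^2,\qquad A=A(M).$$
The $n$-th derived tensor power of $M$ is a direct sum indexed by the sequences $t_1,\dots,t_n$ with $q'_{t_i}=q_{t_{i+1}}$. As a complex of vector spaces, each summand consists of $2^n$ copies of
$$F_{u_{t_n}\cdots u_{t_1}}\ot F_{v_{t_n}\cdots v_{t_1}}.$$
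By Corollary~\ref{Cor: words}, this has homology only in degree $0$, and it is nonzero exactly when $t_1,\dots,t_n$ can be applied in succession to some configuration. This proves (b), and Theorem~\ref{Thm: Koszul} gives (a). The presentation in that theorem is computed from the fixed data by linear algebra.

By Koszul duality \cite[Chapter 2]{PP}, $A^!$ is Koszul and $\operatorname{Ext}^n_{A^!}(k,k)\cong A_n$. The global dimension of a connected graded algebra is the projective dimension of $k$, so $\gldim A^!=\sup\{n\mid A_n\neq0\}$.
\end{proof}

\begin{Cor}\label{Cor: undecidable}
For each of the following properties, there is no algorithm which decides it for all Koszul $k$-algebras given by finite quadratic presentations over the prime field:
\begin{itemize}
\item[(a)] having finite global dimension, or equivalently being homologically smooth;
\item[(b)] being finite dimensional;
\item[(c)] having finite Gelfand-Kirillov dimension;
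\item[(d)] being left noetherian.
\end{itemize}
\end{Cor}

\begin{proof}
The two conditions in (a) both say that the Koszul resolution is finite. This holds for $A^!$ exactly when the machine is mortal.

If the machine is mortal, then $A$ has properties (b), (c) and (d). If not, then $A$ has exponential growth and has none of them; for (d) we use that a one-sided noetherian connected graded algebra has subexponential growth \cite{SZ}. Now apply Theorem~\ref{Thm: Hooper}.
\end{proof}

\begin{Cor}\label{Cor: growth}
Over any field, there is no computable function $f$ such that every Koszul algebra with $n$ generators and finite global dimension has global dimension at most $f(n)$.
\end{Cor}

\begin{proof}
Suppose that $f$ exists. Given a machine, compute $A$ and $n=\dim A_1=\dim A^!_1$. The machine is then mortal if and only if $A_{f(n)+1}=0$. This can be tested by linear algebra, contradicting Theorem~\ref{Thm: Hooper}.
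\end{proof}

\begin{Rem}
If a Koszul algebra with $n$ generators has a quadratic Gr\"obner-Shirshov basis, then its Anick resolution is minimal and its chains are the paths in a graph with $n$ vertices. Its global dimension is then infinite or at most $n$. Corollary~\ref{Cor: growth} shows that no computable bound survives once this hypothesis is dropped. Our algebras have very many generators, and we obtain no information on $\gamma(n)$ for small $n$.
\end{Rem}

\begin{thebibliography}{99}

\bibitem{Anick85} D.~J.~Anick, \emph{Diophantine equations, Hilbert series, and undecidable spaces}, Ann. of Math. (2) \textbf{122} (1985), 87--112.

\bibitem{Anick} D.~J.~Anick, \emph{On the homology of associative algebras}, Trans. Amer. Math. Soc. \textbf{296} (1986), 641--659.

\bibitem{CLZ} J.~Chen, Y.~Liu and G.~Zhou, \emph{Algebraic Morse theory via Homological Perturbation Lemma}, arXiv:2404.10165.

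\bibitem{Hooper} P.~K.~Hooper, \emph{The undecidability of the Turing machine immortality problem}, J. Symbolic Logic \textbf{31} (1966), 219--234.

\bibitem{IS} N.~Iyudu and S.~Shkarin, \emph{Two problems from the Polishchuk and Positselski book on Quadratic algebras}, arXiv:1607.00336.

\bibitem{JW} M.~J\"ollenbeck and V.~Welker, \emph{Minimal resolutions via algebraic discrete Morse theory}, Mem. Amer. Math. Soc. \textbf{197} (2009), no.~923.

\bibitem{NRS} A.~Neeman, A.~Ranicki and A.~Schofield, \emph{Representations of algebras as universal localizations}, Math. Proc. Cambridge Philos. Soc. \textbf{136} (2004), 105--117.

\bibitem{OAI} OpenAI, \emph{An algebra of infinite little finitistic dimension}, preprint, September 2026, github.com/openai/math.

\bibitem{PP} A.~Polishchuk and L.~Positselski, \emph{Quadratic algebras}, University Lecture Series \textbf{37}, Amer. Math. Soc., 2005.

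\bibitem{Pos} L.~Positselski, \emph{Mixed Artin--Tate motives with finite coefficients}, Mosc. Math. J. \textbf{11} (2011), 317--402.

\bibitem{S06} E.~Sk\"oldberg, \emph{Morse theory from an algebraic viewpoint}, Trans. Amer. Math. Soc. \textbf{358} (2006), 115--129.

\bibitem{SZ} D.~R.~Stephenson and J.~J.~Zhang, \emph{Growth of graded noetherian rings}, Proc. Amer. Math. Soc. \textbf{125} (1997), 1593--1605.

\end{thebibliography}

\end{document}
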